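# Gołąb's semicontinuity theorem in higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Gołąb's theorem to the $k$-dimensional Hausdorff measure, under optimal topological assumptions. The measure $\mathcal H^k$ is lower semicontinuous on the compact sets whose balls of radius $r$ have Urysohn $(k-1)$-width at least $\varphi(r)$ if and only if $\int_0(\varphi(r)/r)^k\,dr/r=\infty$. For closed Riemannian $k$-manifolds with contractibility function $\rho$, under Gromov–Hausdorff convergence, the criterion is $\int_0(r/\rho(r))^{k(k-1)/2}\,dr/r=\infty$. The same integrals decide whether all limits of sequences with bounded measure are rectifiable. These results hold in every dimension for Euclidean sets and Riemannian manifolds. They hold for arbitrary metric spaces when $k\le2$, and up to a dimensional factor in the semicontinuity inequality when $k\ge3$.

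## 1. Introduction

Let $K_j$ be continua of bounded length which converge to $K$ in the Hausdorff distance. Gołąb's theorem [Go] asserts that $\mathcal H^1(K)\le\liminf\mathcal H^1(K_j)$, and $K$ is then rectifiable, like every continuum of finite length. Both facts hold in any metric space; see Alberti and Ottolini [AO] for elementary proofs. They underlie existence results for optimal networks [PS], image segmentation [DMS] and crack growth [DT].

Both facts fail for $\mathcal H^k$ with $k\ge2$, even for spheres. A sphere can grow thin branching tentacles of tiny area, whose tips accumulate on a large Cantor set. The known substitutes therefore make quantitative assumptions. Vitushkin bounded the average number of components of plane sections (see [Sw] for the history), while the uniform concentration property of [DMS] and [MS] asks at each scale for a ball of almost full density.

The standard topological assumption is that each ball of radius $r$ be contractible in the concentric ball of radius $\rho(r)$. Greene and Petersen [GP] showed that closed connected Riemannian manifolds with this property and bounded volume are precompact in the Gromov–Hausdorff distance. Sormani and Wenger [SW] proved, in the oriented case, that the limits are rectifiable when $\rho$ is linear. In an appendix to [SW], Schul and Wenger showed that this can fail for a concave $\rho$. Rectifiability of a single metric manifold is known under linear assumptions as well ([BMW], [Ma]), and semicontinuity of volume was studied by Ivanov when the limit is a manifold ([I1], [I2]).

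In this paper we find the exact threshold for both semicontinuity and rectifiability, in two settings.

The first concerns arbitrary compact sets. In a continuum, a small ball of radius $r$ has a component of diameter at least $r$. The $k$-dimensional analogue of the largest diameter of a component is the Urysohn $(k-1)$-width. We show in Theorem 3.1 that both facts persist if balls of radius $r$ have width at least $\varphi(r)$ and
$$\int_0^1\Big(\frac{\varphi(r)}r\Big)^k\,\frac{dr}r=\infty.\tag{1.1}$$

The second concerns closed topological $k$-manifolds with contractibility function $\rho$. In Theorem 4.1 we reach the same conclusions when
$$\int_0^1\Big(\frac r{\rho(r)}\Big)^{k(k-1)/2}\,\frac{dr}r=\infty.\tag{1.2}$$
For surfaces this is the Osgood condition $\int_0dr/\rho(r)=\infty$. For $\rho(r)=r\log^a(1/r)$ it reads $a\le 2/(k(k-1))$. If either integral converges, both conclusions fail in the corresponding class (Theorem 5.1).

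The constant in the semicontinuity inequality is $1$ for subsets of Hilbert spaces, for Riemannian manifolds, and for all metric spaces if $k\le2$. For general metric spaces and $k\ge3$ we only obtain $k^{k/2}$. The optimal constant in that case is tied to Busemann's problem on the minimality of flat discs in normed spaces (see [BI]).

Section 2 collects the results we quote and two consequences of them. Sections 3 and 4 contain the two criteria, and Section 5 the examples.

## 2. Basic facts on width and rectifiability

**2.1. Notation.** The integer $k\ge1$ is fixed. We write $B(x,r)$, $U(x,r)$ and $S(x,r)$ for the closed ball, the open ball and the sphere. The measure $\mathcal H^k$ is normalized to agree with the Lebesgue measure $|\cdot|$ on $\mathbb R^k$, and $\mathcal H^k_\infty\le\mathcal H^k$ is the Hausdorff content. Throughout, $Z$ is a compact metric space. For a Lipschitz map $f$ into $\mathbb R^k$ and a Borel set $A$ we have ([Fe], 2.10.11)
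$$\int_{\mathbb R^k}\#\big(A\cap f^{-1}(y)\big)\,dy\le \operatorname{Lip}(f)^k\,\mathcal H^k(A).\tag{2.1}$$

**2.2. Width.** The *width* $w(A)$ of a compact metric space $A$ is its Urysohn $(k-1)$-width. This is the infimum of all $\delta>0$ such that $A$ has a finite cover by relatively open sets of diameter at most $\delta$, with each point lying in at most $k$ of them. It is monotone under inclusion. By Lebesgue's covering theorem, a $k$-cube of side $\ell$ has width at least $\ell$.

**2.3. Rectifiable sets.** A Borel set is *rectifiable* if $\mathcal H^k$-almost all of it is covered by countably many Lipschitz images of subsets of $\mathbb R^k$. A compact set of finite measure splits into a rectifiable part and a purely unrectifiable part.

By Kirchheim's theorem [Ki], for every $\varepsilon>0$ a rectifiable set is, up to a null set, a countable disjoint union of compact sets, each $(1+\varepsilon)$-bi-Lipschitz to a subset of a $k$-dimensional normed space. We call a set *infinitesimally Euclidean* if, for all its rectifiable subsets and all $\varepsilon$, these norms can be taken Euclidean. Riemannian $k$-manifolds and subsets of Hilbert spaces have this property.

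We rely on the following two theorems.

**2.4. Theorem** (Liokumovich, Lishak, Nabutovsky and Rotman [LLNR]; see also Papasoglu [Pa])**.** *There is $\varepsilon_k>0$ such that, if all balls of radius $t$ in a compact metric space $Y$ have content $\mathcal H^k_\infty$ at most $\varepsilon_kt^k$, then $w(Y)\le t$.*

**2.5. Theorem** (Bate and Weigt [BW], Theorem 1.2, extending Bate [Ba])**.** *Let $A\subset Z$ be purely unrectifiable with $\mathcal H^k(A)<\infty$. Then the maps $f$ with $\mathcal H^k(f(A))=0$ are uniformly dense among the $1$-Lipschitz maps from $Z$ to the Euclidean space $\mathbb R^N$.*

We use Theorem 2.5 in a relative form.

**2.6. Lemma.** *Let $Y\subset Z$ be compact, with finite measure and rectifiable part $R$, and let $Q\subset R$ be compact. Let $f,f_1:Z\to\mathbb R^N$ be Lipschitz maps which agree on $Q$. Then for all $\theta,\eta>0$ there is a Lipschitz map $g$ such that $|g-f|\le\theta$, $g=f_1$ on a neighbourhood of $Q$, and*
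$$\mathcal H^k\big(g(Y\setminus Q)\big)\le\operatorname{Lip}(f)^k\,\mathcal H^k(R\setminus Q)+\eta.$$

**Proof.** Given $\tau>0$, Theorem 2.5 provides $f_2$ with $\operatorname{Lip}(f_2)\le\operatorname{Lip}(f)$, $|f_2-f|\le\tau$ and $\mathcal H^k(f_2(Y\setminus R))=0$. Let $\chi:Z\to[0,1]$ be $1/\tau$-Lipschitz, equal to $1$ where $\operatorname{dist}(\cdot,Q)\le\tau$ and to $0$ where $\operatorname{dist}(\cdot,Q)\ge2\tau$. Set $g:=f_2+\chi(f_1-f_2)$.

On the support of $\chi$ we have $|f_1-f_2|\le C\tau$. Hence $|g-f|\le C\tau$ and $\operatorname{Lip}(g)\le C$, with constants independent of $\tau$. Thus
$$\mathcal H^k\big(g(Y\setminus Q)\big)\le\operatorname{Lip}(f)^k\mathcal H^k(R\setminus Q)+C^k\mathcal H^k\big(Y\cap\{0<\operatorname{dist}(\cdot,Q)<2\tau\}\big),$$
and the last term tends to $0$ with $\tau$. ∎

The next lemma supplies the maps which replace the distance functions used in dimension one.

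**2.7. Lemma.** *Let $R\subset Z$ be rectifiable and $\varepsilon>0$. There are countably many disjoint compact sets $P\subset R$ covering almost all of $R$, and for each $P$ finitely many Lipschitz maps $F_\alpha:Z\to\mathbb R^k$, bi-Lipschitz on $P$, such that:*

*(i) $\sum_\alpha|F_\alpha(A)|\ge(1-\varepsilon)\mathcal H^k(A)$ for every Borel set $A\subset P$;*

*(ii) $\sum_\alpha|F_\alpha(A)|\le\kappa\,\mathcal H^k(A)$ for every rectifiable set $A\subset Z$, where $\kappa=1$ if $k\le2$ or $A$ is infinitesimally Euclidean, and $\kappa=k^{k/2}$ otherwise.*

**Proof.** *Step 1: the linear case.* Let $V$ be a $k$-dimensional normed space with unit ball $B_V$. Its Hausdorff measure is the Haar measure which gives $B_V$ the volume of the Euclidean unit ball. We find linear functionals $\xi=(\xi_1,\dots,\xi_n)$ of norm at most $1$, and linear maps $T_\alpha:\mathbb R^n\to\mathbb R^k$, with two properties:

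- the maps $T_\alpha\xi$ are invertible and satisfy (i) on $V$;
- the maps $T_\alpha\zeta$ satisfy (ii) on $W$, for every $k$-dimensional normed space $W$ and all functionals $\zeta=(\zeta_1,\dots,\zeta_n)$ on $W$ of norm at most $1$.

For $k\ne2$ we use John's ellipsoid, in the spirit of [I2]. Identify $V$ with $\mathbb R^k$ so that the largest ellipsoid in $B_V$ is the Euclidean unit ball. John's theorem gives unit vectors $e_a$ and weights $c_a>0$ such that $\xi_a:=\langle e_a,\cdot\rangle$ has norm $1$ on $V$, $\sum c_ae_a\otimes e_a=\mathrm{Id}$ and $\sum c_a=k$. Take the single map $T(t):=\sum c_at_ae_a$.

Then $T\xi=\mathrm{Id}$, and (i) holds because $B_V$ contains the Euclidean unit ball. By the Cauchy–Schwarz inequality $|T(t)|^2\le\sum c_at_a^2$, so $T\zeta$ is $\sqrt k$-Lipschitz. If $W$ is Euclidean, the same estimate bounds the Hilbert–Schmidt norm of $T\zeta$ by $\sqrt k$, and hence $|\det T\zeta|\le1$.

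For $k=2$ we use Proposition 2.2 of Burago and Ivanov [BI]. It states that
$$\sum_{a<b}p_ap_b\,|\zeta_a\wedge\zeta_b|\le1/|D|$$
whenever $D\subset\mathbb R^2$ is a symmetric convex polygon, $\zeta_a\le1$ on $D$, and $(p_a)$ is a probability vector. Moreover equality holds for suitable $p_a>0$ when the $\zeta_a$ define the pairs of opposite sides of $D$. By approximation, the inequality holds for all symmetric convex bodies.

Choose a symmetric polygon $D\supset B_V$ with $(1-\varepsilon)|D|\le|B_V|$. Let $\xi_a$ and $p_a$ realize equality for $D$, and set $T_{ab}(t):=(\pi p_ap_b)^{1/2}(t_a,t_b)$ for $a<b$. Both properties follow.

*Step 2: the general case.* Decompose $R$ as in 2.3, with $(1+\varepsilon)$-bi-Lipschitz maps $\psi:P\to V$. Extend each $\xi_a\circ\psi/(1+\varepsilon)$ to a $1$-Lipschitz function $f_a$ on $Z$, and set $F_\alpha:=T_\alpha(f_1,\dots,f_n)$. This gives (i) with the constant $(1-\varepsilon)(1+\varepsilon)^{-2k}$, which suffices.

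To prove (ii), decompose $A$ by $(1+\varepsilon')$-bi-Lipschitz maps $\psi':A'\to W$. Extend each $f_a\circ\psi'^{-1}$ to a $(1+\varepsilon')$-Lipschitz function on $W$, and apply Step 1 to the differentials. The area formula gives $\sum_\alpha|F_\alpha(A')|\le\kappa(1+\varepsilon')^{2k}\mathcal H^k(A')$. Sum over the pieces $A'$ and let $\varepsilon'\to0$. ∎

## 3. A criterion for semicontinuity

In this section and the next, $K_j$ are nonempty compact metric spaces which converge to a compact space $K$ in the Gromov–Hausdorff distance, and $\liminf\mathcal H^k(K_j)<\infty$. This includes Hausdorff convergence in a common metric space. We set $\kappa:=1$ if $k\le2$ or all $K_j$ are infinitesimally Euclidean, and $\kappa:=k^{k/2}$ otherwise. The conclusion we seek is
$$K\text{ is rectifiable,}\qquad\mathcal H^k(K)\le\kappa\,\liminf_{j\to\infty}\mathcal H^k(K_j).\tag{3.1}$$

**3.1. Theorem.** *Let $\varphi:(0,1]\to[0,\infty)$ be nondecreasing and satisfy (1.1), and let $0<r_0\le1$. If every ball of radius $r\le r_0$ in every $K_j$ has width at least $\varphi(r)$, then (3.1) holds.*

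**3.2. Remark.** (i) For $k=1$ and $\varphi(r)=r$, the assumption holds for all continua of diameter larger than $2r_0$. This recovers Gołąb's theorem.

(ii) The width is upper semicontinuous under Hausdorff convergence. Hence the nonempty compact subsets of a given compact set in $\mathbb R^n$ which satisfy the assumption form a compact class. If this class is nonempty, $\mathcal H^k+J$ attains its minimum on it for every lower semicontinuous functional $J\ge0$.

(iii) Applied to a constant sequence, the theorem is a rectifiability criterion for a single space of finite measure.

We deduce Theorem 3.1 from a more general statement, which is also needed for manifolds. Its hypothesis is that the width of a ball survives the removal of a few sets.

**3.3. Thick spaces.** Let $0<s\le r$ and $v>0$. A compact metric space is *$(r,s,v)$-thick* if
$$w\Big(B(x,r)\setminus\bigcup_iG_i\Big)>s$$
for every point $x$ and every finite, possibly empty, family of open sets $G_i$ with $\sum_i\max(\operatorname{diam}G_i,s)^{k-1}<v$.

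**3.4. Theorem.** *Let $(r_n,s_n,v_n)$ be triples as above, with $r_n\to0$, $s_{n+1}\le s_n/2$ and*
$$\sum_n\frac{s_nv_n}{r_n^k}=\infty.\tag{3.2}$$
*Assume that, for each $n$, the space $K_j$ is $(r_n,s_n,v_n)$-thick for all large $j$. Then (3.1) holds.*

**Proof of Theorem 3.1.** By (1.1) the function $\varphi$ is positive, and the assumption on the width gives $\varphi(r)\le2r$ for $r\le r_0$. For large $n$ set
$$s_n:=2^{-n},\qquad t_n:=\inf\{r:\varphi(r)>s_n\},\qquad r_n:=2t_n,\qquad v_n:=s_n^{k-1}.$$
Then $s_n\le r_n\to0$. Only the empty family is allowed in 3.3, so every $K_j$ is $(r_n,s_n,v_n)$-thick. The integral (1.1) over $(t_{n+1},t_n)$ is at most $s_n^k/t_{n+1}^k=4^k(s_{n+1}/r_{n+1})^k$, which gives (3.2). ∎

We now turn to Theorem 3.4. Its proof applies one covering argument, Lemma 3.6, to two different measures. The first application shows that $\mathcal H^k(K)$ is finite. The second shows that almost every point of $K$ lies in a rectifiable piece on which no measure is lost in the limit.

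**3.5. Dominating measures.** We embed $K$ and all $K_j$ isometrically in a compact space $Z$, so that $K_j\to K$ in the Hausdorff distance. Passing to a subsequence, we assume that the lower limit in (3.1) is a limit of finite numbers, and that the restrictions $\mu_j$ of $\mathcal H^k$ to $K_j$ converge weakly to a measure $\mu$.

We fix a nonprincipal ultrafilter on $\mathbb N$. A property holds *for most $j$* if the set of indices where it holds belongs to this ultrafilter.

A finite Borel measure $\lambda$ on $Z$ is *dominating* if there is $\gamma>0$ with the following property. Whenever $A\subset Z$ is closed, $s>0$, and $\lambda(B(y,s))\le\gamma s^k$ for all $y\in A$, we have $w(K_j\cap A)\le s$ for most $j$.

**3.6. Lemma.** *If $\lambda$ is dominating, there is $C$ such that $\mathcal H^k(A)\le C\lambda(A)$ for all Borel sets $A\subset K$.*

**Proof.** By outer regularity it suffices to prove $\mathcal H^k(K\cap O)\le C\lambda(O)$ for open $O\subset Z$. Fix $\delta>0$. Call a ball $B(y,t)\subset O$ *heavy* if $t\le\delta$ and $\lambda(B(y,t))>\gamma t^k$. Vitali's lemma gives disjoint heavy balls $B(y_i,t_i)$ such that, for each heavy ball $B(y,t)$, some $i$ satisfies $t_i\ge t/2$ and $d(y,y_i)\le3t_i$. In particular
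$$\sum_it_i^k\le\lambda(O)/\gamma.\tag{3.3}$$
Let $K^\delta:=\{x\in K:B(x,\delta)\subset O\}$ and $X:=K^\delta\setminus\bigcup_iB(y_i,6t_i)$. We claim that $\mathcal H^k(X)=0$.

Take $n$ with $3r_n\le\delta$. For $x\in X$ consider the finite set
$$I_x:=\{i:\ t_i\ge s_n/2,\ d(x,y_i)<4r_n\}.$$
Suppose that $y\in B(x,2r_n)$ and $B(y,s_n)$ is heavy, and take the corresponding $i$. Then $6t_i<d(x,y_i)\le2r_n+3t_i$. Hence $3t_i<2r_n$ and $i\in I_x$. It follows that $\lambda(B(y,s_n))\le\gamma s_n^k$ for every $y$ in the closed set
$$A:=B(x,2r_n)\setminus\bigcup_{i\in I_x}U(y_i,4t_i),$$
and so $w(K_j\cap A)\le s_n$ for most $j$. For large $j$, the ball $B(x,2r_n)$ contains a ball of $K_j$ of radius $r_n$. Thickness therefore forces
$$\sum_{i\in I_x}(8t_i)^{k-1}\ge v_n.$$

Take a maximal set of points of $X$ at mutual distance at least $8r_n$. The corresponding sets $I_x$ are disjoint, so the number $N_n$ of these points satisfies
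$$N_nv_n\le8^{k-1}\sum_{i:\,2t_i\ge s_n}t_i^{k-1}.$$
We multiply by $s_n$ and sum over $n$. The numbers $s_n$ which do not exceed $2t_i$ add up to at most $4t_i$. Thus (3.3) gives $\sum_nN_ns_nv_n<\infty$, and (3.2) yields $\liminf N_nr_n^k=0$. Since $N_n$ balls of radius $8r_n$ cover $X$, the claim follows.

The balls $B(y_i,6t_i)$ thus cover almost all of $K^\delta$, and (3.3) gives $\mathcal H^k_{12\delta}(K^\delta)\le C\lambda(O)$. We conclude because the sets $K^\delta$ increase to $K\cap O$ as $\delta\to0$. ∎

**3.7. Corollary.** *$\mathcal H^k(K)$ is finite.*

**Proof.** It suffices to show that $\mu$ is dominating. Suppose that $\mu(B(y,s))\le\gamma s^k$ for all $y\in A$. Choose a finite $s/2$-dense subset of $A$. For large $j$ we have $\mu_j(B(y,s))\le2\gamma s^k$ at each of its points. Hence all balls of radius $s/2$ in $K_j\cap A$ have content at most $2\gamma s^k$, and Theorem 2.4 applies if $\gamma=2^{-k-1}\varepsilon_k$. ∎

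**3.8. Stable values and essential points.** Let $F:Z\to\mathbb R^k$ be continuous and $O\subset Z$ open. We denote by $\operatorname{St}(F,O)$ the set of all $u\in\mathbb R^k$ for which there is $\delta>0$ such that, for most $j$, every continuous map $G:K_j\cap\overline O\to\mathbb R^k$ with $|G-F|\le\delta$ takes the value $u$.

By translating $G$ we see that all values within $\delta/2$ of $u$ have the same property, with $\delta/2$ in place of $\delta$ and the same indices $j$. In particular $\operatorname{St}(F,O)$ is open. It increases with $O$.

A point $z$ is *essential* for $F$ if $F(z)\in\operatorname{St}(F,O)$ for every open $O\ni z$. It is enough to test a countable base, so the essential points form a Borel set.

We now fix $\varepsilon\in(0,1)$ and apply Lemma 2.7 to the rectifiable part $R$ of $K$. We denote by $E$ the set of points which lie in one of the pieces $P$ and are essential for *all* maps $F_\alpha$ attached to that piece.

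The next proof combines stable values with Bate's perturbations, an idea of David and Le Donne [DL].

**3.9. Lemma.** *For each piece $P$ we have $(1-\varepsilon)\mathcal H^k(E\cap P)\le\kappa\,\mu(P)$.*

**Proof.** Let $O\supset P$ be open, and take compact sets $S_\alpha\subset\operatorname{St}(F_\alpha,O)$. By compactness and 3.8 there is $\delta>0$ such that, for most $j$ and all $\alpha$, every continuous map on $Y:=K_j\cap\overline O$ within $\delta$ of $F_\alpha$ covers $S_\alpha$.

Let $R'$ be the rectifiable part of $Y$. Lemma 2.6, with $f=f_1=F_\alpha$ and a compact set $Q\subset R'$, gives a map $g$ with $S_\alpha\subset F_\alpha(Q)\cup g(Y\setminus Q)$. Letting $Q$ exhaust $R'$ and $\eta\to0$, we get $|S_\alpha|\le|F_\alpha(R')|$. By Lemma 2.7(ii), $\sum_\alpha|S_\alpha|\le\kappa\mu_j(\overline O)$ for most $j$. Therefore
$$\sum_\alpha|\operatorname{St}(F_\alpha,O)|\le\kappa\,\mu(\overline O).$$
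Since $F_\alpha(E\cap P)\subset\operatorname{St}(F_\alpha,O)$, it remains to apply Lemma 2.7(i) and let $O$ shrink to $P$. ∎

**3.10. Lemma.** *The restriction of $\mathcal H^k$ to $E$ is dominating.*

**Proof.** Let $A$ be closed, $s>0$ and $t:=s/5$. Assume that
$$\mathcal H^k(E\cap B(y,s))\le\varepsilon_kt^k/3\quad\text{for all }y\in A.$$
We map $K_j\cap A$, with small fibres, onto a set to which Theorem 2.4 applies. The construction is a variant of the Federer–Fleming projection.

*Step 1: choice of parameters.* Take a $t/2$-dense set $z_1,\dots,z_N$ in $Z$, with $N\ge k$ (repetitions are allowed). Put $\Psi(x):=(d(x,z_a))_{a\le N}$. With the maximum norm on $\mathbb R^N$,
$$d(x,x')-t\le|\Psi(x)-\Psi(x')|\le d(x,x').\tag{3.4}$$
We write $C_N$ for constants depending only on $N$ and $k$. The number $\eta>0$ will be chosen in terms of $N$, $k$ and $t$.

By inner regularity there are disjoint compact sets $Q_0,\dots,Q_m\subset R$, whose union $Q$ satisfies $\mathcal H^k(R\setminus Q)\le\eta$, such that:

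- $Q_0\subset E$;
- for $i\ge1$, the set $Q_i$ lies in one piece $P$, and there is a map $F_i$ attached to $P$ for which no point of $Q_i$ is essential.

Let $A'$ be a finite $t$-dense subset of $A$. For $y\in A'$ the compact set $\Psi(Q_0\cap B(y,s))$ has content at most $\varepsilon_kt^k/3$. We fix $\theta\in(0,t/6)$ so small that the closed $4\theta$-neighbourhood of each of these sets has content at most $2\varepsilon_kt^k/3$.

*Step 2: construction of $g$.* For $i\ge1$ the map $F_i$ is bi-Lipschitz on $Q_i$. So there is a Lipschitz map $h_i:\mathbb R^k\to\mathbb R^N$ with $h_i\circ F_i=\Psi$ on $Q_i$. Using cutoff functions, take a Lipschitz map $f_1$ equal to $h_i\circ F_i$ near $Q_i$ and to $\Psi$ near $Q_0$. Lemma 2.6 gives a Lipschitz map $g:Z\to\mathbb R^N$ with
$$|g-\Psi|\le\theta,\qquad g=h_i\circ F_i\text{ near }Q_i\ (i\ge1),\qquad\mathcal H^k(g(K\setminus Q))\le C_N\eta.$$

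*Step 3: choice of a grid.* For $b\in[0,\theta)^N$, let $\Sigma$ be the closed set of all $p\in\mathbb R^N$ such that $p_a\in b_a+\theta\mathbb Z$ for at least $k$ indices $a$. We apply (2.1) after projecting onto each coordinate $k$-plane. For almost every $b$, the set $T:=K\cap g^{-1}(\Sigma)$ is finite and all sets $h_i^{-1}(\Sigma)$ are locally finite. Averaging over $b$, we can also arrange that
$$\#\big(g(K\setminus Q)\cap\Sigma\big)\le C_N\eta\,\theta^{-k}.\tag{3.5}$$

*Step 4: removal of the inessential points of $T$.* Take $\tau\in(0,\theta)$ so small that the balls $B(z,\tau)$ with $z\in T$ are disjoint. Let $z\in T\cap Q_i$ with $i\ge1$, and put $u:=F_i(z)$. Decreasing $\tau$, we may assume that:

- $g=h_i\circ F_i$ on $B(z,\tau)$;
- $B(z,\tau)$ lies in an open set $O$ with $u\notin\operatorname{St}(F_i,O)$;
- $u$ is the only point of $h_i^{-1}(\Sigma)$ in a neighbourhood of $F_i(B(z,\tau))$.

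The compact shell $B(z,\tau)\setminus U(z,\tau/2)$ contains no point of $T$, so $F_i\ne u$ on its intersection with $K$. Hence, for small $\delta>0$ and all large $j$, we have $|F_i-u|>\delta$ on its intersection with $K_j$.

Since $u\notin\operatorname{St}(F_i,O)$, for most $j$ there is a continuous map $G$ on $K_j\cap B(z,\tau)$ which omits $u$ and satisfies $|G-F_i|\le\delta$. Let $\chi:Z\to[0,1]$ be continuous, equal to $1$ on $B(z,\tau/2)$ and to $0$ outside $U(z,\tau)$. Then $G':=F_i+\chi(G-F_i)$ omits $u$ too. If $\delta$ is small enough, $h_i\circ G'$ avoids $\Sigma$ and is within $\theta$ of $g$. We replace $g$ by $h_i\circ G'$ on $K_j\cap B(z,\tau)$.

Doing this for all such $z$, we obtain for most $j$ a continuous map $g_j:K_j\to\mathbb R^N$ with $|g_j-g|\le\theta$. By compactness, for large $j$ the set $K_j\cap g^{-1}(\Sigma)$ lies in the union of the balls $U(z,\tau)$, $z\in T$. Thus, for most $j$,
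$$g_j^{-1}(\Sigma)\subset\Omega:=\bigcup_{z\in T_0}U(z,\tau),\qquad T_0:=T\setminus(Q_1\cup\dots\cup Q_m).$$

*Step 5: projection.* For these $j$, the compact set $g_j(K_j\setminus\Omega)$ is at distance at least $\beta$ from $\Sigma$, for some $\beta\in(0,\theta/2)$ depending on $j$. So each of its points $p$ has at most $k-1$ coordinates with $\operatorname{dist}(p_a,b_a+\theta\mathbb Z)<\beta$.

Define $\Phi:\mathbb R^N\to\mathbb R^N$ coordinatewise. On the $a$-th axis it collapses each component of $\{\operatorname{dist}(\cdot,b_a+\theta\mathbb Z)\ge\beta\}$ to its midpoint, and is affine in between. The map $\psi_j:=\Phi\circ g_j$ sends $K_j\setminus\Omega$ into finitely many $(k-1)$-planes, and $|\psi_j-\Psi|\le3\theta$. By (3.4),
$$d(x,x')\le|\psi_j(x)-\psi_j(x')|+2t.\tag{3.6}$$

*Step 6: conclusion.* Consider a ball of radius $t$ in $Y:=\psi_j(K_j\cap A)$. By (3.6), its preimage in $K_j\cap A$ lies in $B(y,4t)$ for some $y\in A'$. If this preimage meets $U(z,\tau)$, then $z\in B(y,s)$. Moreover $\psi_j$ maps $K_j\cap U(z,\tau)$ within $4\theta$ of $\Psi(z)$ and within $5\theta$ of $g(z)$. The ball is therefore covered by:

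- finitely many $(k-1)$-planes;
- the closed $4\theta$-neighbourhood of $\Psi(Q_0\cap B(y,s))$;
- the balls of radius $5\theta$ centred at the points counted in (3.5).

Its content is at most $2\varepsilon_kt^k/3+C_N\eta$, which does not exceed $\varepsilon_kt^k$ for small $\eta$. Theorem 2.4 gives $w(Y)\le t$. Pulling covers back by $\psi_j$ and using (3.6), we obtain $w(K_j\cap A)\le3t\le s$. ∎

**Proof of Theorem 3.4.** Lemmas 3.6 and 3.10 give $\mathcal H^k(K\setminus E)=0$, so $K$ is rectifiable. Summing Lemma 3.9 over the disjoint pieces $P$, we get
$$(1-\varepsilon)\mathcal H^k(K)\le\kappa\,\mu(Z)=\kappa\lim_j\mathcal H^k(K_j),$$
and $\varepsilon$ is arbitrary. ∎

## 4. Locally contractible manifolds

From now on $k\ge2$, unless stated otherwise, and $q:=k(k-1)/2$. A *metric manifold* is a metric space homeomorphic to a closed topological $k$-manifold. It need not be orientable, connected or geodesic.

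We consider functions $\rho$ on $(0,1]$ such that $\rho(r)\ge r$ and $\rho(r)/r$ is nonincreasing; this includes all concave functions with $\rho(r)\ge r$. A space is *$\rho$-contractible up to scale $r_0$* if each ball $B(x,r)$ with $r\le r_0$ is contractible in $B(x,\rho(r))$.

**4.1. Theorem.** *Let $\rho$ satisfy (1.2). If the $K_j$ are metric manifolds which are $\rho$-contractible up to a common scale $r_0>0$, then (3.1) holds.*

The exponent $q$ comes from the following estimate.

**4.2. Proposition.** *Let $s>0$ and $L\ge1$, and set $d_l:=(12L)^{l-1}s$ and $r:=9d_k$. Let $M$ be a metric manifold in which every ball $B(x,t)$ with $s\le t\le r$ is contractible in $B(x,Lt)$. Then $M$ is $(r,s,v)$-thick, where $sv=c_kL^{-q}r^k$ and $c_k>0$ depends only on $k$.*

**Proof of Theorem 4.1.** Put $s_n:=2^{-n}$ and $L_n:=\rho(s_n)/s_n$. Condition (1.2) says that $\sum L_n^{-q}=\infty$. The indices with $L_n>2^{n/k}$ contribute a finite sum, and we discard them. Along the remaining ones, $r_n:=9(12L_n)^{k-1}s_n\to0$. Since $\rho(t)\le L_nt$ for $t\ge s_n$, Proposition 4.2 applies as soon as $r_n\le r_0$. It verifies the hypotheses of Theorem 3.4. ∎

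The proof of Proposition 4.2 needs two lemmas. A *$(d_1,\dots,d_m)$-cover* is a cover made of $m$ finite families, the $l$-th of which consists of pairwise disjoint open sets of diameter less than $d_l$. The first lemma adapts the method of minimal separators of [Pa] to several different scales.

**4.3. Lemma.** *Let $d_1=s$ and $d_{l+1}\ge8d_l$. Let a compact subset $Y$ of a metric space be covered by finitely many closed balls $B_i$ of radii $t_i>0$. Assume that, for every $p\in Y$,*
$$\sum_{B_i\cap Y\cap B(p,d_m)\ne\varnothing}\min(t_i,s)\,t_i^{m-1}\le32^{-m}d_1\cdots d_m.\tag{4.1}$$
*Then $Y$ has a $(d_1,\dots,d_m)$-cover.*

**Proof.** Put $d:=d_m$ and discard the balls which miss $Y$. By (4.1), all radii satisfy $t_i<d/16$. For fixed $p$, the set of $t$ for which $B_i$ meets $S(p,t)$ lies in an interval of length $2t_i$.

Disjoint relatively open subsets of a subspace extend to disjoint open subsets of the whole space, with an arbitrarily small increase of the diameters. So we may work with relatively open sets. We argue by induction on $m$.

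If $m=1$, then (4.1) shows that for each $p\in Y$ some sphere $S(p,t)$ with $d/4<t<d/2$ misses $Y$. Thus $Y$ is covered by finitely many relatively open and closed sets of diameter less than $d$, and these can be made disjoint.

Let $m\ge2$. Call a closed set $Y'\subset Y$ a *separator* if $Y\setminus Y'$ is a finite disjoint union of relatively open sets of diameter less than $d$. The set $Y$ itself is one. Put $\omega_i:=\min(t_i,s)t_i^{m-2}$, and choose a separator $Y'$ which minimizes $\sum_{B_i\cap Y'\ne\varnothing}\omega_i$. This sum takes only finitely many values.

For $p\in Y'$ and $d/4<t<d/2$, the set
$$\big(Y'\setminus U(p,t)\big)\cup\big(Y\cap S(p,t)\big)$$
is again a separator. It misses every ball $B_i$ which meets $B(p,d/8)$. By minimality,
$$\sum_{B_i\cap Y'\cap B(p,d/8)\ne\varnothing}\omega_i\le\sum_{B_i\cap Y\cap S(p,t)\ne\varnothing}\omega_i.$$
By (4.1), the mean of the right-hand side over $t$ is at most $8\cdot32^{-m}d_1\cdots d_{m-1}$. Hence $Y'$ satisfies (4.1) with $m-1$ in place of $m$, and so has a $(d_1,\dots,d_{m-1})$-cover. The pieces of $Y\setminus Y'$ form the last family. ∎

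Homology is singular, with coefficients in $\mathbb Z_2$. In the next lemma each family of the cover costs only one contraction, whatever the dimension of the simplices.

**4.4. Lemma.** *Let $M$ and $d_l$ be as in Proposition 4.2, and let $U\subset M$ be the union of the members of a $(5d_1,\dots,5d_{k-1})$-cover. Then every $(k-1)$-cycle in $U$ bounds a chain supported within distance $d_k$ of $U$.*

**Proof.** We use augmented chains, and consider the singular simplices which lie in some member of the cover. The *level* of such a simplex is the least $l$ for which it lies in a member $V$ of the $l$-th family. This $V$ is unique. The empty simplex has level $0$.

For each nonempty $V$ in the $l$-th family, choose $p_V\in V$. The contraction of $B(p_V,6d_l)$ in $B(p_V,6Ld_l)$ gives an operator $C_V$, from chains in the first ball to chains in the second, with $\partial C_V+C_V\partial=\mathrm{id}$.

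Let $\sigma$ be a simplex of level $l$ in $V$. Write $\partial\sigma=\partial'\sigma+\partial''\sigma$, where $\partial'\sigma$ collects the faces of level $l$ and $\partial''\sigma$ those of lower level. The faces of level $l$ are associated with the same $V$. From $\partial\partial=0$ we get $\partial\partial''\sigma=\partial''\partial'\sigma$.

We define linear operators $D$ and $\Pi$ by induction on the level. On the empty simplex, $D=0$ and $\Pi=\mathrm{id}$. For $\sigma$ as above,
$$D\sigma:=C_V(\sigma+D\partial''\sigma),\qquad\Pi\sigma:=C_V\Pi\partial''\sigma.$$
Three facts follow by the same induction.

First, $D\sigma$ and $\Pi\sigma$ are well defined and supported within $d_{l+1}$ of $\sigma$. Indeed the arguments of $C_V$ lie in $B(p_V,5d_l+d_l)$, and $5d_l+6Ld_l\le d_{l+1}$.

Second, $\partial D+D\partial=\mathrm{id}+\Pi$. Indeed
$$\begin{aligned}\partial D\sigma&=\sigma+D\partial''\sigma+C_V(\partial\sigma+\partial D\partial''\sigma)\\&=\sigma+D\partial''\sigma+C_V(\partial'\sigma+D\partial''\partial'\sigma+\Pi\partial''\sigma)\\&=\sigma+D\partial''\sigma+D\partial'\sigma+\Pi\sigma.\end{aligned}$$

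Third, $\Pi\sigma=0$ if $\dim\sigma\ge l\ge1$. For $l=1$ we have $\partial''\sigma=0$. For $l>1$, the simplices of $\partial''\sigma$ have dimension at least $l-1$ and level between $1$ and $l-1$.

After subdivision, a $(k-1)$-cycle $z$ in $U$ consists of simplices of level at most $k-1$. Hence $\Pi z=0$ and $z=\partial Dz$. ∎

**Proof of Proposition 4.2.** Define $v$ by
$$6\cdot3^k\,sv/r=32^{1-k}d_1\cdots d_{k-1}.$$
Then $sv=c_kL^{-q}r^k$. Suppose, for a contradiction, that $A:=B(x,r)\setminus\bigcup G_i$ has width at most $s$ for some $x$ and some family $(G_i)$ as in 3.3.

*Step 1: flattening $A$.* Embed $M$ isometrically in $\ell^\infty$. Take a relatively open cover of $A$ of multiplicity at most $k$ by sets of diameter at most $2s$. Choose a point in each set, and average these points by a subordinate partition of unity. This gives a map $f:A\to\ell^\infty$ with $\|f-\mathrm{id}\|\le2s$, whose image lies in finitely many simplices of dimension at most $k-1$. By Dugundji's theorem applied to $f-\mathrm{id}$, the map $f$ extends continuously to $M$ with the same bound.

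Cover each $f(G_i)$ by a ball of radius $3\max(\operatorname{diam}G_i,s)$, and the simplices by finitely many tiny balls. We obtain a cover of $f(B(x,r))$ by balls $B_i$ whose radii satisfy
$$\sum_i\min(t_i,s)\,t_i^{k-1}\le3^ksv.$$

*Step 2: choice of a sphere.* By averaging, there is $t\in(r/3,2r/3)$ with
$$\sum_{B_i\cap S(x,t)\ne\varnothing}\min(t_i,s)\,t_i^{k-2}\le6\cdot3^ksv/r.$$
Let $M_-$, $Y$ and $M_+$ be the subsets of $M$ where $\|f-x\|$ is respectively smaller than, equal to and larger than $t$. Then $Y\subset B(x,r)$, and Lemma 4.3 applies to $f(Y)$ with $m=k-1$. Taking preimages, we obtain a $(5d_1,\dots,5d_{k-1})$-cover of $Y$ by open subsets of $M$. We keep only the members which meet $Y$, and call their union $U$.

*Step 3: the contradiction.* The component $M_0$ of $x$ is not contained in $B(x,r)$, because this ball is contractible in $M$ while the fundamental class of $M_0$ is nonzero. Take $x'\in M_0$ with $d(x,x')>r$. Then $x\in M_-$ and $x'\in M_+$. Both points are at distance at least $r/3-2s-5d_{k-1}>d_k$ from $U$.

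After subdivision, write the fundamental cycle of $M_0$ as $z_-+z_+$, with $z_\pm$ supported in $M_\pm\cup U$. Then $\partial z_-=\partial z_+$ is a cycle in $U$. By Lemma 4.4 it equals $\partial b$ for a chain $b$ which avoids $x$ and $x'$. The cycle $z_-+b$ is nonzero in $H_k(M,M\setminus\{x\})$ and zero in $H_k(M,M\setminus\{x'\})$. This is impossible, since $x$ and $x'$ lie in the same component. ∎

## 5. Optimality of the integral conditions

**5.1. Theorem.** *(i) Let $k\ge1$, and let $\varphi\ge0$ be a nondecreasing function for which the integral (1.1) is finite. Then there are $r_0>0$ and compact sets $K_j\subset\mathbb R^{k+1}$ of bounded measure, whose balls of radius $r\le r_0$ have width at least $\varphi(r)$, and whose Hausdorff limit does not have $\sigma$-finite measure.*

*(ii) Let $k\ge2$, and let $\rho$ be as in Section 4, with the integral (1.2) finite. Then there are $r_0>0$ and smooth Riemannian manifolds homeomorphic to $S^k$, of bounded volume and $\rho$-contractible up to scale $r_0$, whose Gromov–Hausdorff limit does not have $\sigma$-finite measure.*

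In both cases the limit has infinite measure and is not rectifiable. Combining (ii) with Theorem 4.1, we obtain the following.

**5.2. Corollary.** *For $k\ge2$ and $\rho$ as in Section 4, consider all convergent sequences of closed Riemannian $k$-manifolds $M_j\to K$ which have bounded volume and are $\rho$-contractible up to a common scale. The following are equivalent:*

*(a) $\rho$ satisfies (1.2);*

*(b) $\mathcal H^k(K)\le\liminf\operatorname{vol}(M_j)$ for every such sequence;*

*(c) $K$ is rectifiable for every such sequence.*

Both examples are branching constructions of the kind recalled in the introduction. What matters is the shape of the branches.

**5.3. The tree.** Let $(e_m)_{m\ge m_0}$ be nonnegative and summable. Consider a tree with one vertex in generation $m_0$, in which each vertex of generation $m$ has $n_m\in\{2^k,2^{k+1}\}$ children. Let $N_m$ be the size of generation $m$. Choosing $n_m=2^{k+1}$ infinitely often, but rarely enough, we get
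$$N_m2^{-km}\to\infty,\qquad\sum_mN_m2^{-km}e_m<\infty.\tag{5.1}$$
Suppose that a space carries a probability measure $\nu$ with $\nu(B(x,c2^{-m}))\le C/N_m$ for all $x$ and $m$. Then $\nu(B(x,r))=o(r^k)$ uniformly in $x$. Hence $\nu$ vanishes on sets of finite $\mathcal H^k$ measure, and $\mathcal H^k$ is not $\sigma$-finite on the space.

**Proof of Theorem 5.1(i).** Put $b:=4\sqrt{k+1}$ and $\ell_m:=\varphi(b2^{-m})$. The numbers $e_m:=(2^m\ell_m)^k$ are summable. Choose $m_0$ such that $r_0:=b2^{-m_0}\le1$ and $e_m\le1$ for $m\ge m_0$.

Realize the tree by nested closed dyadic cubes of $\mathbb R^{k+1}$, of side $2^{-m}$ in generation $m$. In each of them place a $k$-cube of side $\ell_m$. Let $K_j$ be the union of the $k$-cubes of generations at most $j$. By (5.1), $\mathcal H^k(K_j)$ is bounded.

Let $x$ lie in a $k$-cube of generation $m$, and let $b2^{-n-1}<r\le b2^{-n}$ with $n\ge m_0$. Then $K_j\cap B(x,r)$ contains a $k$-cube of side $\ell_n\ge\varphi(r)$. Indeed, if $n\le m$ we take the one placed in the ancestor of generation $n$, and if $n>m$ we take a subcube containing $x$.

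The limit of the $K_j$ contains the compact set defined by the nested dyadic cubes. The uniform measure on the branches of the tree induces on it a measure as in 5.3. ∎

**Proof of Theorem 5.1(ii).** We write $\lesssim$ for inequalities up to constants depending only on $k$.

*Step 1: parameters.* Put $\Lambda_m:=\min_{0\le i\le m}2^{m-i}\,\rho(2^{-i})/2^{-i}$. Then
$$\Lambda_m\le\Lambda_{m+1}\le2\Lambda_m,\qquad\Lambda_m\le2^m\rho(2^{-m}),\qquad\sum_m\Lambda_m^{-q}<\infty.$$
Set $L_m:=\Lambda_m/H$, where $H=H(k)$ is chosen in Step 5. Take $m_0$ with $L_{m_0}\ge2^{k+10}$, and take the tree of 5.3 with $e_m:=L_m^{-q}$. Finally let
$$a_l(m):=2^{-m}L_m^{1-l},\qquad l=1,\dots,k.$$
Note that $2^{-k}\le a_l(m+1)/a_l(m)\le1/2$.

*Step 2: construction.* To each vertex of generation $m\le j$ assign a flat rectangle $[0,a_1(m)]\times[0,a_2(m)]$. Glue the sides $\{0\}\times[0,a_2(m+1)]$ of its children isometrically to segments of $(a_1(m)/2,a_1(m))\times\{0\}$. We keep these segments at distance at least $a_2(m)$ from each other and from the corners. The result is a flat polygonal disc $P$.

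Let $D:=P\times[0,1]^{k-2}$, with coordinates $u_3,\dots,u_k$ on the cube. Over a rectangle of generation $m$ we give $D$ the metric $g_P+\sum_{l\ge3}a_l(m)^2du_l^2$. Let $M_j$ be the double of $D$ along its boundary, with the length distance. It is a topological $k$-sphere. Its volume is $2\sum_{m\le j}N_m2^{-km}L_m^{-q}$, which is bounded by (5.1).

*Step 3: some contractible sets.* Call a closed disc $P'\subset P$, or a closed interval $I\subset[0,1]$, *interior* if it misses the boundary of $P$ or of $[0,1]$. Call it *one-sided* if it meets that boundary in an arc or in a single point. Let $V=P'\times I_3\times\dots\times I_k$, and let $\widehat V$ be its preimage in $M_j$.

If all factors are interior, $\widehat V$ consists of two disjoint copies of $V$. If some factor is one-sided, retracting it onto its boundary part shows that $V\cap\partial D$ is contractible. Then $\widehat V$ is contractible too. In both cases the components of $\widehat V$ are contractible, and their diameter is at most twice the intrinsic diameter of $V$.

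*Step 4: contraction of balls.* Let $x\in M_j$ lie over a point $p$ in a rectangle of generation $m$, and let $t\le2^{-m_0}/16$. Write $a_l:=a_l(m)$, and fix a small $c=c(k)>0$. The ball $B(x,t)$ is connected, so it suffices to enclose it in a set $\widehat V$ as in Step 3.

*Case 1: $t\ge ca_2$.* Let $n\le m$ be the largest integer with $2^{-n}\ge16t$. We take all $I_l=[0,1]$ and choose $P'$ as follows.

- If $n>m_0$, cut the ancestor of generation $n-1$ crosswise at a quarter of its length. Let $P'$ be everything beyond the cut, descendants included.
- If $n=m_0$ and $p$ lies in the first quarter of the initial rectangle, let $P'$ be the first half of that rectangle.
- Otherwise, let $P'$ be everything beyond the cut at one eighth of the initial rectangle.

Then $P'$ is one-sided, $B(x,t)\subset\widehat V$, and $V$ has intrinsic diameter $\lesssim2^{-n}\lesssim\max(t,2^{-m})\lesssim L_mt$.

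*Case 2: $t<ca_2$.* Within distance $a_2$ of $p$ only the generations $m-1,m,m+1$ occur, and within distance $20t$ there is at most one corner of $P$. Hence the ball of radius $t$ about $p$ lies in a disc $P'$ of diameter $\lesssim t$ which is interior or one-sided. Indeed, if this ball misses $\partial P$ we take the ball itself, and otherwise we take a ball centred at a boundary point or at a corner.

The projection of $B(x,t)$ to the $l$-th interval lies in an interval $I_l$ of length $\lesssim t/a_l$. If $t<ca_l$, this length is less than $1$, so $I_l$ is interior or one-sided. Thus, if $t<ca_k$, Step 3 applies to a set $V$ of diameter $\lesssim t$.

Otherwise there is $l\in\{2,\dots,k-1\}$ with $ca_{l+1}\le t<ca_l$. We enlarge one factor, if necessary, to make it one-sided. For $l\ge3$ we extend $I_l$ to one endpoint of $[0,1]$. For $l=2$ we replace an interior $P'$ by its convex hull with a point of $\partial P$ nearest to $p$. Now $V$ has intrinsic diameter $\lesssim a_l=L_ma_{l+1}\lesssim L_mt$.

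Altogether, $B(x,t)$ contracts within distance $\lesssim L_mt$ of $x$ if $t\le2^{-m}$, and within distance $\lesssim t$ if $t>2^{-m}$. In the first case $L_mt\le\rho(t)/H$. In the second, $t\le L_{m_0}t\le\rho(t)/H$. So $B(x,t)$ always contracts within distance $\lesssim\rho(t)/H$.

*Step 5: smoothing.* Replace the coefficients $a_l(m)$, $l\ge3$, by comparable smooth functions on $P$. Round the corners of $D$ in a thin collar. Since the faces meet at angles $\pi/2$ or $3\pi/2$, the bi-Lipschitz distortion is bounded in terms of $k$. The double now has a continuous metric tensor, which we approximate uniformly by a smooth one.

All distances have changed by a factor depending only on $k$. Since $\rho(Ct)\le C\rho(t)$ for $C\ge1$, a large choice of $H(k)$ makes the smoothed manifolds $\rho$-contractible up to a scale independent of $j$.

*Step 6: the limit.* Every point of $M_j$ lies within distance $\lesssim2^{-m}$ of the part over the generations at most $m$. So the $M_j$ are uniformly totally bounded, and a subsequence converges to a compact space $K$.

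Let $\nu_j$ be the uniform probability measure on $N_j$ points of $M_j$, one over the far end of each rectangle of generation $j$. A path joining two such points with different ancestors in generation $m$ must cross the first half of one of these ancestors. Hence, for a small $c'=c'(k)>0$, every set of diameter at most $3c'2^{-m}$ has $\nu_j$-measure at most $1/N_m$ when $m\le j$. A weak limit of the $\nu_j$ is then a probability measure on $K$ as in 5.3. ∎
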